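\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\begin{document}

\title{Long range rumor processes on $\Z$ and the Kac--Thompson problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rumor starts at the origin of $\Z$, and an informed individual passes it to each individual at distance $k$ with probability $1-e^{-J(k)}$, independently. This is one-dimensional long range percolation. For an arbitrary sequence $J\ge0$, with no monotonicity or regularity, let
$\lambda=\liminf_n(\log n)^{-1}\sum_k\min(k,n)J(k)$.
We prove that the rumor survives for some finite value of $J(1)$ if, and only if, $\lambda>1$. Moreover, the survival probability $\theta$ either vanishes or satisfies $\lambda\theta^2\ge1$.

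It follows that an Ising or Potts ferromagnet on $\Z$ with summable couplings $J$ has spontaneous magnetization at low temperature if, and only if, $\lambda>0$. This solves the problem raised by Kac and Thompson in 1969. The proof alternates a block renormalization with a random contraction process.
\end{abstract}

\maketitle

\section{Introduction}

Stochastic models of rumors go back to Daley and Kendall \cite{DK} and Maki and Thompson \cite{MT}, who adapted the SIR epidemic to a finite, well mixed population. When the population is infinite and arranged in space, the first question is whether the rumor survives. On a line this requires transmissions of unbounded range, and one would like to know exactly how many.

For the firework process of Junior, Machado and Zuluaga \cite{JMZ} the answer is complete. In that model a spreader informs everybody within a random distance $R$ on its right. Put $\alpha_i=P(R\le i)$, with $0<\alpha_0<1$. Gallo, Garcia, Junior and Rodr\'iguez \cite{GGJR} related the process to a discrete renewal process and proved that, whatever the law of $R$, the rumor survives with positive probability exactly when
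\begin{equation}\label{eq:fire}
\sum_{n\ge1}\ \prod_{i=0}^{n-1}\alpha_i<\infty .
\end{equation}
The renewal structure exists because a spreader skips nobody. It disappears in the standard epidemic model, where contacts are independent and a long jump leaves the individuals in between ignorant. The informed set is then a cluster of long range percolation, and its survival is tied, through the random-cluster representation, to the phase transition of one-dimensional ferromagnets.

For these models the question is an old one. Let $J(k)\ge0$ be the strength of the interaction at distance $k$. Ruelle \cite{Ru} showed that the Ising chain has no phase transition if $\sum kJ(k)<\infty$. Kac and Thompson \cite{KT} asked for a necessary and sufficient condition, and conjectured that for summable $J$ it is $\sum kJ(k)=\infty$. Dyson proved that there is a transition for $J(k)=k^{-s}$, $1<s<2$ \cite{D1}, and disproved the conjecture \cite{D2}. Fr\"ohlich and Spencer \cite{FS} settled the case $s=2$. For percolation, Newman and Schulman \cite{NS} proved survival when $\liminf k^2J(k)>1$ and $J(1)$ is large. Aizenman and Newman \cite{AN} proved that a positive survival probability $\theta$ satisfies $\theta^2\limsup k^2J(k)\ge1$. These results were carried over to Ising and Potts models in \cite{ACCN,IN}, and were given short proofs by Duminil-Copin, Garban and Tassion \cite{DGT}. For general $J$, the uniqueness criterion of Berbee \cite{Be} gives a necessary condition for a transition. To our knowledge no matching sufficient condition was known. The classical ones require a lower bound on $J(k)$ at all large distances.

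In this paper we give a necessary and sufficient condition for every $J$. It depends only on the decay exponent $\lambda$ of the terms of the firework series \eqref{eq:fire}, formed with the longest contact of an individual as its radius. For percolation we find the exact threshold $\lambda=1$, and we prove the inequality of Aizenman and Newman with $\lambda$ in place of $\limsup k^2J(k)$.

Several of our tools are borrowed. The overlapping blocks with dense clusters, the bridging of a bad block, and the recursion for uncrossed intervals are adapted from \cite{DGT}, which builds on \cite{NS,AN}. They do not suffice for general $J$, because survival may depend on edges far longer than any cluster formed by the shorter ones. The graph then looks like a lattice of higher, possibly unbounded, dimension. We cross such ranges of scales by counting cuts with random contractions, an idea due to Karger \cite{KS,Ka}. We claim no novelty for the principle that contraction turns an isoperimetric inequality into a bound on cuts; see \cite{EST} for the role of such bounds in percolation. What we need is a weighted version that loses only a small fraction of the weight of a cut, and a choice of scales along which the two methods can be alternated.

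\section{Models and main results}

Throughout, $J=(J(k))_{k\ge1}$ is a sequence in $[0,\infty)$. For real $t>0$ let
\[
S(t):=\sum_{k\ge1}\min(k,t)J(k),\qquad T(t):=\sum_{k>t}J(k),
\]
and let
\[
\lambda:=\liminf_{n\to\infty}\frac{S(n)}{\log n}\in[0,\infty].
\]
The value of $J(1)$ has no effect on $\lambda$. If $J$ is summable, $S$ is nondecreasing and concave, $S(0+)=0$, and
\begin{equation}\label{eq:tail}
tT(t)\le2\big(S(t)-S(t/2)\big).
\end{equation}

\subsection{The rumor process with independent contacts}

There is one individual at each site of $\Z$, and at first only $0$ is informed. A newly informed individual $x$ makes one attempt to inform each ignorant $y$. The attempts are independent and succeed with probability $1-e^{-J(|x-y|)}$. Each pair is tested at most once. Hence the final informed set has the law of the cluster $C(0)$ in the random graph where each edge $\{x,y\}$ is open with probability $1-e^{-J(|x-y|)}$, independently. We call $J(|x-y|)$ the \emph{weight} of the edge, and we put
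\[
\theta=\theta(J):=P(|C(0)|=\infty).
\]
If $J$ is not summable, then $\lambda=\infty$ and $\theta=1$. If it is summable, then $\theta<1$.

Let $R$ be the length of the longest open edge going from $0$ to the right, with $R=0$ if there is none. Then $\alpha_i=P(R\le i)=e^{-T(i)}$, and therefore
\begin{equation}\label{eq:link}
\prod_{i=0}^{n-1}\alpha_i=e^{-S(n)} .
\end{equation}
So $\lambda$ is the decay exponent of the terms of \eqref{eq:fire}.

\begin{theo}\label{theo:main}
For every $J$ the following holds.
\begin{enumerate}[(i)]
\item If $\lambda\le1$, then $\theta=0$.
\item If $\lambda>1$, then $\theta\to1$ as $J(1)\to\infty$, the other values of $J$ being fixed.
\end{enumerate}
\end{theo}

Item (i) is a consequence of the next result and of the fact that $\theta<1$ for summable $J$.

\begin{theo}\label{theo:gap}
If $\theta>0$, then $\lambda\theta^2\ge1$.
\end{theo}

\begin{ex}
We always have $\liminf k^2J(k)\le\lambda\le\limsup k^2J(k)$. Thus Theorems \ref{theo:main} and \ref{theo:gap} contain the results of \cite{NS,AN} quoted above.
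\end{ex}

\begin{ex}
Suppose that the contacts beyond nearest neighbors occur only at prime distances, with $J(k)=\beta k^{-2}\log k$. Mertens' theorem gives $\lambda=\beta$, so the threshold is $\beta=1$. If they occur only at powers of two, with $J(2^j)=\beta2^{-j}$, then $\lambda=\beta/\log2$ and the threshold is $\beta=\log2$. In both cases $\liminf k^2J(k)=0$ and $\limsup k^2J(k)=\infty$.
\end{ex}

\subsection{Ising and Potts ferromagnets}

Let $J$ be summable and let $q\ge2$ be an integer. The Potts model gives a configuration $\sigma\in\{1,\dots,q\}^\Z$ the formal weight $\exp(\beta\sum_{x<y}J(y-x)\mathbf 1\{\sigma_x=\sigma_y\})$. The case $q=2$ is the Ising model. Let $M_q(\beta):=(qP(\sigma_0=1)-1)/(q-1)$ be the spontaneous magnetization, computed in the infinite volume state with boundary condition $1$.

\begin{theo}\label{theo:KT}
The following statements are equivalent.
\begin{enumerate}[(a)]
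\item $\lambda>0$.
\item For some $\beta<\infty$, the firework series \eqref{eq:fire} associated with $\beta J$ converges.
\item For some $\beta<\infty$, $\theta(\beta J)>0$.
\item For some $\beta<\infty$, $M_q(\beta)>0$.
\end{enumerate}
If $0<\lambda<\infty$, the percolation transition is discontinuous: at $\beta_c:=\inf\{\beta:\theta(\beta J)>0\}$ we have $\theta(\beta_cJ)\ge(\beta_c\lambda)^{-1/2}$.
\end{theo}

The necessity of (a) for the spin models also follows from \cite{Be}. The main new assertion of Theorem \ref{theo:KT} is its sufficiency.

\begin{ex}
Let $J$ be supported on $\{1,k_1,k_2,\dots\}$, where $k_1=2$ and $k_{j+1}=2^{2^{k_j}}$. First take $J(k_j)=k_j^{-1/2}$. Then $S(k_{j+1}^{1/2})=O(k_j^{1/2})$, so $\lambda=0$. There is no transition, although $\sum_{k\le n}kJ(k)\ge\sqrt n$ infinitely often. Next take $J(k_j)=2^{-j}$. Then $S(n)\ge n2^{-j-1}$ for $k_j\le n<k_{j+1}$, so $\lambda=\infty$. There is a transition, although $\sum_{k\le n}kJ(k)=o(\log\log n)$ along a subsequence. Hence the edges longer than $n$ cannot be left out of $S(n)$.
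\end{ex}

\section{The random contraction process}\label{sec:con}

This section concerns an arbitrary finite weighted graph. Let $V$ be a finite set, and give each pair $e$ of vertices, called a \emph{bond}, a weight $w(e)\ge0$. Bonds are open independently, with probability $1-e^{-w(e)}$. In addition, each vertex is open or closed according to some random rule which is independent of the bonds. The \emph{clusters} are the components of the graph formed by the open bonds with two open endpoints. In particular, a closed vertex is a cluster by itself. For $A\subset V$, let $\partial A$ be the total weight of the bonds between $A$ and $V\setminus A$. We say that $A$ is \emph{sealed} if it is a union of clusters.

Fix distinct vertices $u,v$ and an integer $1\le s\le|V|/2$. A nonempty set is \emph{eligible} if it contains neither $u$ nor $v$, or if it has fewer than $s$ elements. Let $\mathcal A$ be the family of sets $A$ with $u\in A$, $v\notin A$, $|A|\ge s$ and $|V\setminus A|\ge s$. Put $\psi(x):=(\log x)/x$, which is decreasing on $[e,\infty)$.

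\begin{prop}\label{prop:con}
Let $\epsilon\ge0$ and let $\Phi:[1,\infty)\to[e,\infty)$ be nondecreasing. Assume that
\begin{enumerate}[(H1)]
\item $P(A\text{ is sealed})\le e^{-(1-\epsilon)\partial A}$ for every $A\subset V$;
\item $\partial B\ge\Phi(|B|)$ for every eligible $B$ with $|B|\le|V|/2$.
\end{enumerate}
Let $\kappa:=4\sum_{j\ge0:\,2^j\le|V|}\psi(\Phi(2^j))$, and suppose that $\epsilon+\kappa\le1$. Then the probability that $u$ and $v$ lie in distinct clusters, both of size at least $s$, is at most
\[
2\exp\Big(-(1-\epsilon-\kappa)\min_{A\in\mathcal A}\partial A\Big).
\]
\end{prop}

\begin{proof}
\emph{The process.} We define a Markov chain on the partitions of $V$, starting from the partition into singletons. At each step select a smallest eligible part $B$, breaking ties by a fixed rule.
\begin{itemize}
\item If $|B|\le|V|/2$, choose a bond $e$ leaving $B$ with probability $w(e)/\partial B$, and merge the two parts that it joins.
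\item If $|B|>|V|/2$, then $B$ is the only eligible part and contains neither $u$ nor $v$. Merge it with the part of $u$ or with the part of $v$, by a fair coin.
\end{itemize}
The chain stops without output if $u$ and $v$ fall in the same part. Otherwise it stops when no eligible part is left. Two parts then remain, and the part of $u$ is the output. Let $Q(A)$ be the probability that the output is $A$, so that $\sum_AQ(A)\le1$.

A selected part either merges with an eligible part, and then at least doubles, or it joins a part which is not eligible and is never selected again. Consequently,
\begin{equation}\label{eq:disj}
\text{the selected parts with size in $[2^j,2^{j+1})$ are pairwise disjoint.}
\end{equation}

\emph{Choice of a cut.} Fix $A\in\mathcal A$, and call $A$ and $V\setminus A$ the two \emph{sides}. For a set $B$ contained in one side, write $\partial B=w_{\rm in}(B)+w_{\rm out}(B)$. Here $w_{\rm in}(B)$ is the weight of the bonds from $B$ to the rest of its side, and $w_{\rm out}(B)$ is the weight of the bonds from $B$ to the other side. We call $B$ \emph{exposed} if it is eligible and $w_{\rm out}(B)>w_{\rm in}(B)$. Let $E_A$ be the event that every exposed set is joined by an open bond to the rest of its side.

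Suppose that $u$ and $v$ lie in distinct clusters of size at least $s$. Among the sealed sets containing $u$ and not $v$, choose $A$ with $\partial A$ minimal. Then $A\in\mathcal A$, and $E_A$ occurs. Indeed, an exposed set $B$ with no open bond to the rest of its side would be sealed. Being eligible, it could then contain neither $u$ nor $v$. Moving it to the other side would lower $\partial A$ by $w_{\rm out}(B)-w_{\rm in}(B)>0$.

The event $E_A$ depends only on the bonds within the sides, so it is independent of the event that $A$ is sealed. By (H1), the probability to be bounded is at most $\sum_{A\in\mathcal A}e^{-(1-\epsilon)\partial A}P(E_A)$. It therefore suffices to prove that
\begin{equation}\label{eq:cut}
P(E_A)\le2e^{\kappa\,\partial A}\,Q(A),\qquad A\in\mathcal A .
\end{equation}

\emph{Proof of \eqref{eq:cut}.} Let $\mathcal P$ be a partition in which every part lies in one side. Let $c(\mathcal P)$ be the probability that every exposed union of parts is joined by an open bond to the rest of its side. For the partition into singletons this is $P(E_A)$. Let $B$ be the part selected in $\mathcal P$, and suppose that $|B|\le|V|/2$. For a bond $e$ from $B$ to the rest of its side, let $\mathcal P/e$ be the partition after the merger. The event that defines $c(\mathcal P/e)$ contains the one that defines $c(\mathcal P)$, and it does not depend on the state of $e$. We claim that
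\begin{equation}\label{eq:step}
c(\mathcal P)\le r(B)\sum_e\frac{w(e)}{\partial B}\,c(\mathcal P/e),
\qquad r(B):=\exp\big(2w_{\rm out}(B)\psi(\partial B)\big),
\end{equation}
where the sum is over these bonds $e$.

If $w_{\rm out}(B)\le w_{\rm in}(B)$, average the inequality $c(\mathcal P)\le c(\mathcal P/e)$ with weights $w(e)/w_{\rm in}(B)$. This gives \eqref{eq:step}, because $\partial B\ge e$ and so
\[
\frac{\partial B}{w_{\rm in}(B)}\le\exp\frac{2w_{\rm out}(B)}{\partial B}\le r(B).
\]
Otherwise $B$ is exposed and one of the bonds $e$ must be open. Hence $c(\mathcal P)\le\sum_ew(e)c(\mathcal P/e)$. This also gives \eqref{eq:step}, because now $\partial B=\exp(\partial B\,\psi(\partial B))\le r(B)$.

The coefficients $w(e)/\partial B$ are the transition probabilities of the chain. The output is $A$ exactly when all mergers take place within the sides. Iterate \eqref{eq:step}, and allow a factor $2$ for the coin step, which can only be the last step. We obtain $P(E_A)\le2Q(A)\max\prod r(B)$, where the product is over the other selected parts and the maximum is over the runs with output $A$. By \eqref{eq:disj}, the numbers $w_{\rm out}(B)$ with $|B|\in[2^j,2^{j+1})$ add up to at most $2\,\partial A$. By (H2), $\psi(\partial B)\le\psi(\Phi(2^j))$ for these parts. Thus $\prod r(B)\le e^{\kappa\,\partial A}$.
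\end{proof}

\section{Proofs}

\subsection{Survival}

We prove Theorem \ref{theo:main}(ii), and we may assume that $J$ is summable. In this subsection $S$ and $T$ are computed \emph{without the term $k=1$}, so they do not depend on $J(1)$. Fix $\gamma\in(0,1/2)$ with $(1-2\gamma)\lambda>1$, and put $\eta:=\gamma^2/100$. For all sufficiently large $n$,
\begin{equation}\label{eq:scale}
S(n)\ge4\qquad\text{and}\qquad\log n\le(1-2\gamma)S(n).
\end{equation}
The powers of two in this range are called \emph{scales}. For a scale $n$, let $L(n)$ be the least power of two with $L(n)\ge S(n)^4$. We say that $n$ is \emph{quiet} if
\[
S(2n)-S(n/L(n))\le\eta S(n).
\]
The first lemma shows that $S$ grows quickly in the absence of quiet scales.

\begin{lemma}\label{lem:growth}
There is a constant $C=C(\eta)$ with the following property. If $K\le n$ are scales and no scale strictly between them is quiet, then $\log(n/K)\le C(\log S(n))^2$.
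\end{lemma}

\begin{proof}
Put $n_0=n$ and, as long as $n_i\ge4K$, put $n_{i+1}=n_i/(2L(n_i/2))$. The scale $n_i/2$ is not quiet, so $S(n_i)\ge(1+\eta)S(n_{i+1})$. Hence the recursion stops after at most $1+\log S(n)/\log(1+\eta)$ steps. Each step divides $n_i$ by at most $4S(n)^4\le S(n)^5$, and the last term is smaller than $4K$.
\end{proof}

\subsubsection*{Finitely many quiet scales}
In this case Lemma \ref{lem:growth} gives $S(2^j)\ge e^{c\sqrt j}$ for some $c>0$ and all large $j$. Let $b=J(1)\ge e$, and let $B\subset\Z$ be a finite set made of $r\ge1$ maximal intervals. One of them has at least $|B|/r$ points. So $B$ meets at least $\min(k,|B|/r)$ residue classes modulo $k$, and each of these contains an edge of length $k$ leaving $B$. Therefore $\partial B\ge\Phi(|B|)$, where
\[
\Phi(x):=\min_{r\ge1}\big(rb+S(x/r)\big)\ge\max\big\{b,\ \min(\sqrt x,S(\sqrt x))\big\}.
\]
The last inequality is obtained by separating $r\ge\sqrt x$ from $r<\sqrt x$. By dominated convergence, $\sum_{j\ge0}\psi(\Phi(2^j))\to0$ as $b\to\infty$.

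Identify all the sites outside $[-n,n]$ with a single vertex $v$. Apply Proposition \ref{prop:con} with $u=0$, $s=1$, $\epsilon=0$ and no closed vertices. For large $b$ it gives $P(C(0)\subset[-n,n])\le2e^{-b/2}$ for every $n$. Hence $\theta\ge1-2e^{-b/2}$, and the proof is complete in this case.

\subsubsection*{The coarse model}
From now on there are infinitely many quiet scales. An interval of $2K$ sites is \emph{$\delta$-good} if the open edges with both ends in it form a component that misses at most $\delta K$ of its sites. Let $p(K,\delta)$ be the probability that it is not $\delta$-good.

Fix quiet scales $K<K'$ and $\delta\le\eta$, and put
\[
N:=K'/K,\qquad\rho:=1/S(K),\qquad\bar k:=2K'/L(K'),\qquad\bar m:=\bar k/K\le2N/S(K')^4 .
\]
Let $V=\{0,\dots,2N-2\}$. Declare $i\in V$ open if $I_i:=[iK,(i+2)K)$ is $\delta$-good, and in that case let $C_i$ be its large component. The states of the even sites are independent, and so are those of the odd sites. If $i$ and $i+1$ are open, then $C_i$ and $C_{i+1}$ intersect, since $I_i\cap I_{i+1}$ has $K$ points.

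For $m\ge2$, assign to the pair $\{i,i+m\}$ the edges $\{x,x+k\}$ with $iK\le x<(i+1)K$, $\lfloor k/K\rfloor=m$ and $k\le\bar k$. These edges go from $I_i$ to $I_{i+m}$. They have length at least $2K$, so they do not affect the states of the sites, and distinct pairs receive disjoint sets of edges. If $i$ and $i+m$ are open, then for each $k$ at least $(1-2\eta)K$ of them join $C_i$ to $C_{i+m}$. Put
\[
W(m):=(1-2\eta)K\sum_{k\le\bar k,\ \lfloor k/K\rfloor=m}J(k),\qquad m\ge2 .
\]
In the \emph{coarse model} on $V$, the sites have the states just defined and the bonds of length one are open. A bond of length $m\ge2$ is open with probability $1-e^{-W(m)}$, independently of everything else. Clusters are defined as in Section \ref{sec:con}.

The two models can be coupled so that the sets $C_i$ of a coarse cluster lie in a single component of $[0,2K')$. The intervals $I_i$ with $i$ even tile $[0,2K')$. So a coarse cluster that misses at most $\rho N$ sites yields a component that misses at most $\delta KN+2K\rho N$ points. Thus
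\begin{equation}\label{eq:coarse}
p(K',\delta+2\rho)\le P(F),\qquad F:=\{\text{every coarse cluster misses more than $\rho N$ sites}\}.
\end{equation}
We shall need the quantities
\[
d:=\sum_{m\ge2}W(m),\qquad\sigma(t):=\sum_{m\ge2}\min(m,t)W(m),\qquad H:=\sum_{m\ge2}mW(m)=\sigma(N).
\]

\begin{lemma}\label{lem:weights}
We have $d\le\eta S(K)$, $H\le S(K')$, and
\[
\sigma(t)\ge(1-5\eta)S(Kt)-(1+\eta)S(K),\qquad1\le t\le N.
\]
\end{lemma}

\begin{proof}
Since $K$ is quiet, $d\le K\sum_{k\ge2K}J(k)\le S(2K)-S(K)\le\eta S(K)$. Also $H\le\sum_{2\le k\le\bar k}kJ(k)\le S(K')$.

Since $K'$ is quiet, $S(\bar k)\ge(1-\eta)S(K')$, and \eqref{eq:tail} gives $\bar kT(\bar k)\le2\eta S(K')$. Put $y=\min(Kt,\bar k)$. For $k\ge2K$ we have
\[
K\min(\lfloor k/K\rfloor,t)\ge\min(k,y)-\min(k,2K),
\]
and for $k<2K$ the right-hand side is nonpositive. Summing over $k\le\bar k$,
\[
\sigma(t)\ge(1-2\eta)\big[S(y)-yT(\bar k)-S(2K)\big].
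\]
If $y=\bar k$, then $S(y)-yT(\bar k)\ge(1-3\eta)S(K')\ge(1-3\eta)S(Kt)$. If $y=Kt$, concavity gives $y/\bar k\le S(y)/S(\bar k)$, and so $yT(\bar k)\le3\eta S(Kt)$. In both cases we conclude with $S(2K)\le(1+\eta)S(K)$.
\end{proof}

We now bound $P(F)$ in two situations. In both lemmas, ``$K$ large'' means that $S(K)$ exceeds a constant depending only on $\gamma$, and we write $p=p(K,\delta)$.

\begin{lemma}[Short step]\label{lem:short}
Suppose that $K$ is large, $p\le e^{-\gamma S(K)}$ and $\log N\le\gamma S(K)/2$. Then
\[
P(F)\le Np\,\exp\big(S(K)-S(K')+9\eta S(K')\big).
\]
\end{lemma}

\begin{proof}
Condition on the states of the sites. Let $j$ be the number of closed sites, and put $z=2e^{d+1}$. We claim that the conditional probability of $F$ is at most $2z^je^{-H}\mathbf 1\{j\ge1\}$. This is clear if $j=0$ or $j\ge H$, so let $1\le j<H$. Then $\bar m\ge2$. Note also that $2\bar mH\le4N/S(K')^3\le\rho N$.

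The open sites form at most $j+1$ runs of consecutive sites, and each run is connected. Suppose that $F$ occurs. Color red the cluster of a longest run, and color blue the other open sites. There are more than $\rho N-j$ blue sites, in at most $j$ runs. Hence some blue run has length at least $\bar m$, and so does some red run.

For $2\le m\le\bar m$, every residue class modulo $m$ thus contains both colors. At least $m-j$ classes contain no closed site, and each of them contains a bond of length $m$ between a red and a blue site. These bonds have total weight at least $H-jd$, and they are all closed. There are at most $2^{j+1}$ colorings of the runs, which proves the claim.

For large $K$ we have $Npz^2\le\exp(-\gamma S(K)/2+2\eta S(K)+4)\le1$. The Cauchy--Schwarz inequality, applied to the even and the odd sites, gives $Ez^j\le(1+pz^2)^N\le1+2Npz^2$. Since $z^j\mathbf 1\{j\ge1\}\le2(z^j-1)$, we obtain
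\[
P(F)\le8Npz^2e^{-H}\le Np\,e^{2d+6-H}.
\]
By Lemma \ref{lem:weights}, $H\ge S(K')-S(K)-6\eta S(K')$ and $2d+6\le3\eta S(K')$.
\end{proof}

\begin{lemma}[Long step]\label{lem:long}
Suppose that $K$ is large, $p\le e^{-\gamma S(K)}$ and $\log N>\gamma S(K)/2$. Suppose also that no scale strictly between $K$ and $K'$ is quiet. Then
\[
P(F)\le\exp\big(-(1-9\eta)S(K')\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:growth},
\begin{equation}\label{eq:small}
S(K)+\log N=O\big((\log S(K'))^2\big).
\end{equation}
Hence $H\ge1$ by Lemma \ref{lem:weights}, and $\bar m\ge2$ is an integer. Put $b=\gamma S(K)/10$, and close each coarse bond of length one with probability $e^{-b}$, independently. This can only increase $P(F)$. Let $U\subset V$ be an interval with at least $4\bar mH$ sites. We check the hypotheses of Proposition \ref{prop:con} for the model restricted to $U$.

\emph{Hypothesis (H1).} Let $A\subset U$, and let $w_y$ be the weight of the bonds at $y$ which cross between $A$ and $U\setminus A$. Then $\sum_yw_y=2\,\partial A$ and $w_y\le2b+2d\le0.4\gamma S(K)$. Given the sites, $A$ is sealed with probability at most $\exp(-\partial A+\sum_{y\text{ closed}}w_y)$. By Cauchy--Schwarz again,
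\[
E\exp\Big(\sum_{y\text{ closed}}w_y\Big)\le\prod_y\big(1+p(e^{2w_y}-1)\big)^{1/2}\le\exp\big(2pe^{0.8\gamma S(K)}\,\partial A\big)\le e^{\eta\,\partial A}.
\]
So (H1) holds with $\epsilon=\eta$.

\emph{Hypothesis (H2).} Let $\Phi(x):=\min_{r\ge1}(rb+\sigma(x/r))$, so that $b\le\Phi\le b+H$. Take $B\subset U$ with $1\le|B|\le|U|/2$, and let $r\ge1$ be the number of bonds of length one leaving $B$. Both $B$ and $U\setminus B$ consist of at most $r$ runs.

If $r>|U|/(2\bar m)$, then $r>2H$ and $\partial B\ge2Hb\ge b+H$. Otherwise $U\setminus B$ has a run of length at least $\bar m$, and so it meets every residue class modulo $m$, for each $m\le\bar m$. The set $B$ meets at least $\min(m,|B|/r)$ of these classes, and each such class contains a bond of length $m$ leaving $B$. In both cases $\partial B\ge\Phi(|B|)$. Separating $r\ge H$ from $r<H$ in the definition of $\Phi$, we also find that
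\begin{equation}\label{eq:sat}
\Phi(x)\ge H\qquad\text{for }x\ge\bar mH .
\end{equation}

\emph{The constant $\kappa$.} For $x\le2N$, Lemma \ref{lem:weights} gives
\[
\Phi(x)\ge\min\big(\sqrt x,\sigma(\sqrt x)\big)\ge\min\big(\sqrt x,\tfrac12S(K\sqrt x)\big)-2S(K).
\]
Moreover $2S(K)=20b/\gamma\le20\Phi(x)/\gamma$. With Lemma \ref{lem:growth}, this shows that $\Phi(2^j)\ge\max(b,ce^{c\sqrt j})$ for $2^j\le2N$, where $c>0$ depends only on $\gamma$. By dominated convergence, $\kappa\le\eta$ when $K$ is large.

\emph{Most sites lie in large clusters.} Let $n_1=4\bar m\lceil S(K')\rceil$, and call a cluster \emph{large} if it has at least $n_1/2$ sites. We have $n_1\le16N/S(K')^3\le\rho N/2$. Cut $V$ into $M\ge N/n_1$ consecutive intervals of $n_1$ sites, leaving fewer than $n_1$ sites over. For such an interval $U$, let $Z_U$ be the fraction of its sites which are not in a large cluster of the model restricted to $U$.

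By Proposition \ref{prop:con} with $s=1$, two given sites of $U$ fail to be connected in $U$ with probability at most $2e^{-b/2}$. The variable $Z_U$ is at most twice the fraction of sites not connected to a given one. Hence $EZ_U\le4e^{-b/2}\le\rho/100$. The variables $Z_U$ of alternate intervals are independent, so
\[
E\exp\Big(\sum_UZ_U\Big)\le\prod_U\big(Ee^{2Z_U}\big)^{1/2}\le e^{\rho M/20}.
\]
Since $\rho M\ge S(K')^2/16$, it follows that
\[
P\Big(\sum_UZ_U\ge\rho M/4\Big)\le e^{-\rho M/5}\le e^{-H}.
\]
Outside this event, at most $n_1\rho M/4+n_1\le\rho N$ sites of $V$ are not in a large cluster of $V$.

\emph{There is only one large cluster.} Apply Proposition \ref{prop:con} to $V$ with $s=n_1/2$. By \eqref{eq:sat}, every $A\in\mathcal A$ has $\partial A\ge H$. Summing over $u$ and $v$, the probability that there are two large clusters is at most $8N^2e^{-(1-2\eta)H}$.

Altogether, $P(F)\le9N^2e^{-(1-2\eta)H}$. Since $H\ge(1-5\eta)S(K')-2S(K)$, the lemma follows from \eqref{eq:small}.
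\end{proof}

\begin{proof}[End of the proof of Theorem \ref{theo:main}(ii)]
Let $K_0$ be a large quiet scale. Given $K_i$, write $S_i=S(K_i)$. Let $K_{i+1}$ be the largest quiet scale in $(K_i,K_ie^{\gamma S_i/2}]$ if there is one. Otherwise let it be the smallest quiet scale above $K_i$. In both cases
\[
\log K_{i+2}\ge\log K_i+\gamma S_i/2 .
\]
Together with \eqref{eq:scale}, this has two consequences. First,
\begin{equation}\label{eq:sum}
\sum_{l\le i}S_l\le2S_i+\frac4\gamma\log K_i\le\frac8\gamma S_i .
\end{equation}
Second, $\log K_{i+2}\ge(1+\gamma/2)\log K_i$. So the numbers $\delta_i:=\sum_{l<i}2/S_l$ increase to a limit $\delta_\infty=O(1/\log K_0)$. We take $K_0$ so large that $\delta_\infty\le\eta$.

Put $D_i=-\log p(K_i,\delta_i)$. Since $p(K_0,0)\le2K_0e^{-J(1)}$, we have $D_0\ge S_0$ for all large $J(1)$. We claim that then
\begin{equation}\label{eq:ind}
D_i\ge S_i-\log K_i-9\eta\sum_{l\le i}S_l\qquad\text{for all }i .
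\end{equation}
Assume this for some $i$. By \eqref{eq:scale} and \eqref{eq:sum}, $D_i\ge(2\gamma-72\eta/\gamma)S_i\ge\gamma S_i$. So one of Lemmas \ref{lem:short} and \ref{lem:long} applies to $K_i$ and $K_{i+1}$. By \eqref{eq:coarse}, either
\[
D_{i+1}\ge D_i+S_{i+1}-S_i-\log(K_{i+1}/K_i)-9\eta S_{i+1}
\]
or $D_{i+1}\ge(1-9\eta)S_{i+1}$. Each of these gives \eqref{eq:ind} for $i+1$.

By translation invariance, $P(|C(0)|\ge K_i)\ge(1-e^{-\gamma S_i})(1-\delta_i/2)$. Thus $\theta\ge1-\delta_\infty/2$ for all large $J(1)$, and $\delta_\infty$ can be made arbitrarily small by the choice of $K_0$.
\end{proof}

\subsection{Extinction}

We prove Theorem \ref{theo:gap}. Suppose, for a contradiction, that $\theta>0$ and $\lambda\theta^2<1$. Then $J$ is summable. Choose $\lambda'>\lambda$ and $t>\theta^2$ with $\lambda't<1$. Choose $r$ such that $\theta_r:=P(C(0)\not\subset[-r,r])$ satisfies $\theta_r^2<t$. Finally choose an integer $\ell$ so large that, with $M=2^{\ell-3}$,
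\begin{equation}\label{eq:ell}
\theta_r^2<t(1-1/M)^4\qquad\text{and}\qquad\lambda't(1+14/\ell)<1-4/\ell .
\end{equation}

An edge is \emph{anchored} if, after it is removed, each of its endpoints is connected to a site at distance more than $r$ from that endpoint. It is \emph{useful} if it is open and anchored. The condition at an endpoint depends only on the edges that touch its $r$-neighborhood. The edges that join the two neighborhoods have total weight tending to $0$ as the length of the edge grows. So there is $K_*>2r$ such that every edge $e$ longer than $K_*$ satisfies
\begin{equation}\label{eq:anch}
P(e\text{ is anchored})\le t(1-1/M)^4 .
\end{equation}

Let $X_K(z)$ be the event that no open path with edges of length at most $K$ goes from $(-\infty,z-3K]$ to $[z+3K,\infty)$. It is decreasing, it has positive probability, and it depends only on edges of length at most $K$ inside the \emph{zone} $(z-4K,z+4K)$.

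\begin{lemma}\label{lem:rec}
Let $K\ge K_*$, $K'=8MK$ and $0<q\le\min\{1/M,P(X_K(0))\}$. Then
\[
P(X_{K'}(0))\ge\frac M2\,q\,e^{-t\,g(K)},\qquad g(K):=\sum_{K<k\le K'}kJ(k)+7KT(K).
\]
\end{lemma}

\begin{proof}
Consider the points $z=0,8K,\dots,8(M-1)K$, whose zones are disjoint. Let $\mathcal E(z)$ be the set of edges $\{x,y\}$, $x<y$, with length in $(K,K']$ and such that $[x,y]$ meets $[z-3K,z+3K]$. Their total weight is at most $g(K)$.

If $X_K(z)$ occurs and no edge of $\mathcal E(z)$ is useful, then $X_{K'}(0)$ occurs. To see this, take a self-avoiding open path that violates $X_{K'}(0)$. It crosses $[z-3K,z+3K]$, so it must use an edge of $\mathcal E(z)$. The endpoints of that edge lie in $[-2K',2K']$, at distance more than $r$ from both ends of the path. Hence the edge is useful.

Using independent coins, \emph{mark} each $z$ with probability exactly $q$, in such a way that $X_K(z)$ occurs when $z$ is marked. The marks are independent, and there is at least one with probability $1-(1-q)^M\ge Mq/2$. Let $Z$ be the first marked point. Let $\mathcal G$ be generated by the coins and the edges of length at most $K$, and put $a_e=P(e\text{ is anchored}\mid\mathcal G)$. Write $J_e$ for the weight of $e$. On $\{Z=z\}$, the Harris inequality and convexity give
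\[
P(\text{no edge of $\mathcal E(z)$ is useful}\mid\mathcal G)\ge\prod_{e\in\mathcal E(z)}\big(1-a_e(1-e^{-J_e})\big)\ge\exp\Big(-\sum_{e\in\mathcal E(z)}a_eJ_e\Big).
\]
By Jensen's inequality, it is now enough to show that $P(e\text{ is anchored}\mid Z=z)\le t$.

The edges of length at most $K$ that affect the anchoring of $e$ lie within distance $2K$ of its endpoints, so they involve at most four zones. The condition that an earlier point is unmarked can be dropped, by independence, for all other zones. Therefore
\[
P(e\text{ is anchored}\mid Z=z)\le(1-q)^{-4}P(e\text{ is anchored}\mid z\text{ is marked})\le t .
\]
The last step uses the Harris inequality and \eqref{eq:anch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:gap}]
Consider the $\ell$ sequences $K_i=2^{h+i\ell}$, $i\ge0$, where $h$ takes $\ell$ consecutive values with $2^h\ge K_*$. By \eqref{eq:tail}, $\sum_{2\le2^j\le n}2^jT(2^j)\le2S(n)$. So for each $n$, one of these sequences satisfies $\sum_{K_i\le n}K_iT(K_i)\le2S(n)/\ell$. There are infinitely many $n$ with $S(n)\le\lambda'\log n$, and one sequence serves for infinitely many of them. Fix that sequence. For these $n$, define $m$ by $K_m\le n<K_{m+1}$. Then
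\[
t\sum_{i<m}g(K_i)\le\lambda't(1+14/\ell)\log n,\qquad m\log(M/2)=(1-4/\ell)\log n+O(1).
\]
By \eqref{eq:ell}, the products $\prod_{i<m}\frac M2e^{-t\,g(K_i)}$ are unbounded.

Define $q_0=\min\{1/M,P(X_{K_0}(0))\}>0$ and
\[
q_{i+1}=\min\Big\{\frac1M,\ \frac M2\,q_i\,e^{-t\,g(K_i)}\Big\}.
\]
Lemma \ref{lem:rec} gives $P(X_{K_i}(0))\ge q_i$ for all $i$. Since the products are unbounded, $q_{i+1}=1/M$ for infinitely many $i$. For such $i$ we have $t\,g(K_i)\le\log(M/2)$. Hence $K_{i+1}T(K_{i+1})\le8MK_iT(K_i)$ is bounded by a constant $C$.

For these values $K=K_{i+1}$, consider the event that $X_K(-4K)$ and $X_K(4K)$ occur and that no open edge longer than $K$ touches $[-7K,7K]$. By the Harris inequality its probability is at least $M^{-2}e^{-30C}$. On this event $[-K,K]$ meets no infinite cluster. But $\theta>0$, so by ergodicity an infinite cluster exists almost surely, and it meets $[-K,K]$ with probability tending to one. This is a contradiction.
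\end{proof}

\subsection{Ising and Potts ferromagnets}

\begin{proof}[Proof of Theorem \ref{theo:KT}]
Replacing $J$ by $\beta J$ multiplies $S$ and $\lambda$ by $\beta$. By \eqref{eq:link}, the series in (b) is $\sum_ne^{-\beta S(n)}$. It converges if $\beta\lambda>1$. Its terms are nonincreasing, so convergence forces $ne^{-\beta S(n)}\to0$, and hence $\beta\lambda\ge1$. Thus (a) and (b) are equivalent. Theorem \ref{theo:main}(i) shows that (c) implies (a).

Assume (a), and let $g$ be the greatest common divisor of the support of $J$. Identifying $g\Z$ with $\Z$ replaces $\lambda$ by $\lambda/g$, so we may take $g=1$. There is then a self-avoiding path from $0$ to $1$ made of $h$ edges of positive weight, for some $h$. Each edge belongs to at most $h$ translates of this path.

Fix $\beta_0$ with $\beta_0\lambda>1$. For $\beta>\beta_0$, replace each edge of weight $\beta J(k)$ by independent parallel edges: one of weight $\beta_0J(k)$, and $h$ of weight $(\beta-\beta_0)J(k)/h$. This does not change the law of the clusters. Give each translate of the path its own copies among the latter edges. The translates are then open independently, with probability tending to $1$ as $\beta\to\infty$, and they act as additional edges of length one. Theorem \ref{theo:main}(ii), applied to $\beta_0J$, gives (c).

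For (d) we use the following facts from \cite{ACCN}. The magnetization $M_q(\beta)$ equals the percolation probability of the wired random-cluster measure with parameters $q$ and $p_k=1-e^{-\beta J(k)}$. This measure lies stochastically between the independent percolation measures with parameters $p_k/(p_k+q(1-p_k))$ and $p_k$. By concavity of $x\mapsto x^{1/q}$, the first parameter is at least $1-e^{-\beta J(k)/q}$. Hence
\[
\theta(\beta J/q)\le M_q(\beta)\le\theta(\beta J),
\]
and (c) is equivalent to (d).

Finally, let $0<\lambda<\infty$, so that $1/\lambda\le\beta_c<\infty$. Theorem \ref{theo:gap} gives $\theta(\beta J)\ge(\beta\lambda)^{-1/2}$ for $\beta>\beta_c$. The function $\theta(\beta J)=1-\sum_{A\text{ finite}}P(C(0)=A)$ is upper semicontinuous, because each term is continuous in $\beta$. Let $\beta\downarrow\beta_c$.
\end{proof}

\section{Discussion and possible extensions}

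We close with one remark and three questions that are not settled here.
\begin{enumerate}
\item Informing everybody up to the farthest contact, as in the firework process, does not move the threshold. Once $J(1)$ is large, the two rumors can behave differently only when $\lambda=1$. In that case the series \eqref{eq:fire} may converge, whereas the rumor with independent contacts always dies out.
\item If contacts are made only to the right, as in \cite{GGJR}, the informed set is an oriented cluster. Theorem \ref{theo:main}(i) still gives extinction for $\lambda\le1$. Survival is known for $J(k)\sim\beta k^{-2}$ with $\beta>1$ and $J(1)$ large \cite{MSV}. We do not know whether $\lambda>1$ suffices in general, since Proposition \ref{prop:con} uses the symmetry of connections.
\item For the Potts model with a large nearest neighbor coupling, our results give no magnetization when $\beta\lambda\le1$ and positive magnetization when $\beta\lambda>q$. In view of \cite{IN}, the exact threshold should be $\beta\lambda=1$ for every $q$.
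\item When $\lambda=\infty$, Theorem \ref{theo:gap} gives no information at $\beta_c$. It would be interesting to know whether the percolation transition is then continuous for every summable $J$.
\end{enumerate}

\end{document}
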